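\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\S}{\mathfrak{S}}
\newcommand{\K}{\mathfrak{K}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{section}{part}

\title[Carleman Estimate and Controllability]{A New Carleman Estimate\\
and Exact Controllability\\ in the Parabolic Signorini Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{93B05, 35K85, 35B60}
\keywords{Signorini problem, monotone boundary conditions, mixed problem,
Carleman estimate, quantitative unique continuation, controllability}

\begin{document}

\begin{abstract}
We prove a global Carleman estimate for the heat operator in which the
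boundary condition is replaced by the energy inequality. It holds in
Lipschitz domains with small constant, and it gives quantitative unique
continuation uniformly over all mixed boundary conditions and all Robin
coefficients with a given lower bound.

As a consequence, the heat equation with an arbitrary monotone boundary
law, such as the Signorini condition or the radiation law, can be steered
from any initial state to any trajectory, in any time, by a control
supported in any open set. The cost does not depend on the law. In
$C^{1,1}$ domains it has the optimal order $e^{C/T}$.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{The heat equation with a monotone boundary law}

Let $\Omega$ be a bounded domain in $\R^n$ with outer unit normal $\nu$,
and let $\omega\subset\Omega$ be a nonempty open set. Put
$Q=\Omega\times(0,T)$, $Q_\omega=\omega\times(0,T)$ and
$\Sigma=\partial\Omega\times(0,T)$. Consider the problem
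\[
\partial_tu-\Delta u=f+\chi_\omega h\quad\text{in }Q,\qquad
-\partial_\nu u\in\beta(x,u)\quad\text{on }\Sigma,
\]
where $\beta(x,\cdot)$ is a maximal monotone graph, $f$ is a given source
and $h$ is a \emph{control}. The model case is the \emph{Signorini
condition}, or boundary thin obstacle condition,
\[
u\geq\psi,\qquad \partial_\nu u\geq0,\qquad (u-\psi)\,\partial_\nu u=0,
\]
which describes a semipermeable wall, see \cite{DL}. Other examples are
the Stefan--Boltzmann law $\partial_\nu u+|u|^3u=0$ and the \emph{mixed
problem}, where $u=0$ on a subset of $\partial\Omega$ and
$\partial_\nu u=0$ on the rest.

The problem is \emph{exactly controllable to trajectories} in time $T$ if,
for every initial state and every solution $\bar u$ with $h=0$, some
control produces $u(T)=\bar u(T)$. We ask whether this holds for every
$T>0$ and for data of any size. Behind this is a question of unique
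continuation. The difference $w=u-\bar u$ formally satisfies a Robin
condition $\partial_\nu w+qw=0$, but nothing is known about $q(x,t)$ except
that $0\leq q\leq\infty$. In the Signorini problem both extreme values
occur, on sets bounded by two moving free boundaries.

\subsection*{Earlier developments}

Null controllability of the linear heat equation is due to Lebeau and
Robbiano \cite{LR} and to Fursikov and Imanuvilov \cite{FI}.
Fern\'andez-Cara, Gonz\'alez-Burgos, Guerrero, and Puel \cite{FGGP1}
treated Robin coefficients $q\in L^\infty(\Sigma)$, with a bound for the
cost that is exponential in $\|q\|_\infty^2$. From it they derived
controllability to trajectories for locally Lipschitz laws of slightly
superlinear growth \cite{FGGP2}. For regular laws without a growth
restriction, Doubova, Fern\'andez-Cara, and Gonz\'alez-Burgos \cite{DFG}
obtained null controllability for small data and, in the monotone case, in
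large time. Approximate controllability of variational inequalities was
studied by D\'iaz \cite{Di}.

To our knowledge, global exact controllability in small time has remained
open for both the Signorini and the Stefan--Boltzmann conditions, even in
smooth domains. Monotonicity alone does not suggest a positive answer: if a
superlinear absorption acts in the interior instead of on the boundary, the
answer is negative, see Ani\c{t}a and Tataru \cite{AT}.

For the mixed problem with a smooth interface, a Carleman estimate was
proved by Cornilleau and Robbiano \cite{CR} by microlocal methods. For the
Dirichlet condition in nonsmooth domains, Apraiz, Escauriaza, Wang, and
Zhang \cite{AEWZ} proved observability when $\Omega$ is Lipschitz and
locally star-shaped, a class that contains the $C^1$ domains.

\subsection*{Main results}

We answer the question affirmatively. If $\Omega$ is of class $C^{1,1}$
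and $0<T\leq1$, there is a control with
\[
u(T)=\bar u(T),\qquad
\|h\|_{L^2(Q_\omega)}\leq e^{C/T}\|u(0)-\bar u(0)\|_{L^2(\Omega)},
\]
where $C$ depends only on $\Omega$ and $\omega$, and not on $\beta$, $f$ or
$\bar u$; see Theorem~\ref{thm:control}. The order $e^{C/T}$ is optimal
already for the Dirichlet condition \cite{Mi}. In $C^1$ domains the result
holds with cost $e^{C/T^m}$ for every $m>1$, and in Lipschitz domains with
small constant it holds with $m=2$.

The main tool is Theorem~\ref{thm:carleman}, a Carleman estimate for all
functions $w$ such that
\[
\int_{\partial\Omega}w\,\partial_\nu w\leq M\int_{\partial\Omega}w^2
\]
in a weak sense. No boundary condition is imposed. The difference of two
solutions with the same monotone law has this property with $M=0$.

The usual proofs produce boundary terms containing $\partial_\nu w$ and the
tangential and time derivatives of $w$, and we have no information on
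these. We therefore cut $w$ off in a thin layer along $\partial\Omega$,
whose width depends on the Carleman parameter. The energy inequality bounds
the resulting error by the size of $w$ in a layer further inside, with a
loss that is polynomial in the ratio of the two widths. The weight gains an
exponential factor between the two layers, and so the error can be absorbed.

Several ingredients are borrowed. The interior computation and the
treatment of the critical points of the weight follow \cite{FI}. Weights
containing a power between $1$ and $2$ of the distance to the boundary were
used, without boundary conditions, by Escauriaza, Seregin, and \v{S}ver\'ak
\cite{ESS} for backward uniqueness in a half-space. The fixed point method
that leads from linear to nonlinear controllability is standard, see
\cite{FPZ}, \cite{DFG}.

\subsection*{Structure of the paper}

Part~\ref{part:one} concerns unique continuation.
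\begin{itemize}
\item Sections~\ref{sec:norm} and \ref{sec:uc} introduce the class $\S(M)$
and state the estimates.
\item Section~\ref{sec:weight} constructs the weight.
\item Section~\ref{sec:two} treats the interior and the boundary layer
separately, and Section~\ref{sec:uc-proofs} combines the two bounds.
\end{itemize}
Part~\ref{part:two} concerns controllability.
\begin{itemize}
\item Sections~\ref{sec:norm2} and \ref{sec:known} fix the notion of
solution and list the facts we quote.
\item Section~\ref{sec:control} states the results, and
Section~\ref{sec:control-proofs} proves them.
\end{itemize}

\part{Dissipative Functions}
\label{part:one}

\section{Normalization}
\label{sec:norm}

Throughout, $n\geq2$, $\Omega$ is a bounded connected Lipschitz domain,
$d(x)=\operatorname{dist}(x,\partial\Omega)$, and $\H=\partial_t-\Delta$.
We assume $0<T\leq1$ and, after shrinking $\omega$, that
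$\omega\Subset\Omega$.

\begin{definition}
For $M\geq0$, the class $\S(M)$ consists of the functions
$w\in C([0,T];L^2(\Omega))\cap L^2(0,T;H^1(\Omega))$ such that the
distribution $\H w$ belongs to $L^2(Q)$ and
\begin{equation}\label{eq:diss}
\frac12\frac{d}{dt}\int_\Omega w^2+\int_\Omega|\nabla w|^2
\leq\int_\Omega w\,\H w+M\int_{\partial\Omega}w^2
\quad\text{in }\mathcal D'(0,T).
\end{equation}
We allow $w$ to be vector valued, in which case products are scalar
products.
\end{definition}

\begin{definition}
We call $\Omega$ \emph{$\delta$-flat} if near each boundary point it is, in
some orthonormal coordinates, the region above the graph of a function with
Lipschitz constant at most $\delta$. A number $m\in[1,2]$ is
\emph{admissible} for $\Omega$ if either
\begin{enumerate}
\item[(a)] $m=1$ and $\Omega$ is of class $C^{1,1}$, or
\item[(b)] $m>1$ and $\Omega$ is $\delta$-flat, where
$\delta=\delta(n,m)>0$ is fixed in Section~\ref{sec:weight}.
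\end{enumerate}
\end{definition}

In a $C^1$ domain every $m\in(1,2]$ is admissible. From now on $m$ is
admissible. Unless stated otherwise, positive constants $c,C$ depend only
on $\Omega$, $\omega$, $m$, and $a\simeq a'$ means $ca\leq a'\leq Ca$.

\section{Unique continuation: statement of main results}
\label{sec:uc}

Given $s\geq1$ and a continuous function $\phi\geq0$ on $\overline\Omega$,
we set
\begin{equation}\label{eq:Phi}
\theta(t)=\frac st+\frac s{T-t},\qquad \tau=\theta^m,\qquad
\Phi(x,t)=G(\tau\phi)-\Lambda\tau,
\end{equation}
where $G(r)=r-\log(1+r)$ and $\Lambda=2\max\phi$. Thus
$-\Lambda\tau\leq\Phi\leq-\Lambda\tau/2$.

\begin{theorem}[Carleman estimate]\label{thm:carleman}
There are a constant $C$ and a function $\phi$, positive in $\Omega$ and
zero on $\partial\Omega$, with the following property. For each $M\geq0$
there is $s_0=s_0(\Omega,\omega,m,M)$ such that
\begin{equation}\label{eq:carleman}
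\int_Q\big(\tau|\nabla w|^2+\tau^3w^2\big)e^{2\Phi}
\leq C\int_Q|\H w|^2e^{2\Phi}+C\int_{Q_\omega}\tau^3w^2e^{2\Phi}
\end{equation}
for all $s\geq s_0$ and $w\in\S(M)$.
\end{theorem}

\begin{theorem}[Observability]\label{thm:obs}
Let $w\in\S(M)$ satisfy $|\H w|\leq M(|w|+|\nabla w|)+|f|$ with
$f\in L^2(Q)$. Then, with $C=C(\Omega,\omega,m,M)$,
\[
\|w(T)\|_{L^2(\Omega)}\leq
e^{C/T^m}\big(\|w\|_{L^2(Q_\omega)}+\|f\|_{L^2(Q)}\big).
\]
\end{theorem}

\begin{theorem}[Stationary estimate]\label{thm:stat}
Let $u\in H^1(\Omega)$ satisfy $\Delta u\in L^2(\Omega)$ and
$\int_\Omega(|\nabla u|^2+u\Delta u)\leq M\int_{\partial\Omega}u^2$. Then
for all $\lambda\geq1$, with $C=C(\Omega,\omega,m,M)$,
\[
\|u\|_{L^2(\Omega)}\leq \exp\big(C\lambda^{\frac m{m+1}}\big)
\big(\|u\|_{L^2(\omega)}+\|\Delta u+\lambda u\|_{L^2(\Omega)}\big).
\]
\end{theorem}

For example, in a $C^{1,1}$ domain the eigenfunctions of the mixed problem
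with eigenvalue $\lambda\geq1$ satisfy
$\|u\|_{L^2(\Omega)}\leq e^{C\sqrt\lambda}\|u\|_{L^2(\omega)}$, with one
constant for all choices of the Dirichlet set.

\section{The weight function}
\label{sec:weight}

Fix a ball $\omega_0\Subset\omega$.

\begin{lemma}[Regularized distance]\label{lem:rho}
In case \textup{(b)}, assume that $\delta$ is below a small dimensional
constant. There are $\rho\in C^\infty(\Omega)$ and $d_0>0$ such that
$\rho\simeq d$ and $|\nabla\rho|\leq C$ in $\Omega$,
$|\nabla\rho|\geq c$ in $\Omega\setminus\omega_0$, and
\[
\rho\leq2d,\qquad|\nabla\rho|\geq\tfrac12,\qquad
|D^j\rho|\leq C_n\,\eta\,d^{1-j}\quad(j=2,3,4)\qquad\text{in }\{d<d_0\}.
\]
Here $C_n$ is dimensional, $\eta=Cd$ in case \textup{(a)}, and
$\eta=\delta$ in case \textup{(b)}.
\end{lemma}

\begin{proof}
Take a Whitney decomposition of $\Omega$ into cubes of diameters $r_i$, and
the associated partition of unity $\xi_i$, with $|D^j\xi_i|\leq C_nr_i^{-j}$
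for $j\leq4$; see \cite[Chapter VI]{St}. Let $y_i$ be a boundary point
nearest to the $i$-th cube. For small $r_i$, the boundary in
$B_{100r_i}(y_i)$ is a graph in some inward unit direction $\nu_i$, with
slope at most $\eta_i$. Here $\eta_i=Cr_i$ in case (a) and $\eta_i=\delta$
in case (b). Hence the affine function $P_i(x)=(x-y_i)\cdot\nu_i$ satisfies
\[
|d-P_i|\leq C_n\eta_ir_i\quad\text{in }\Omega\cap B_{20r_i}(y_i).
\]
If $x$ lies in the supports of $\xi_i$ and $\xi_l$, both $P_i$ and $P_l$
obey this bound on $B_{d(x)/2}(x)$. Being affine, they satisfy
$|P_i-P_l|+d\,|\nu_i-\nu_l|\leq C_n\eta d$ at $x$. Near $\partial\Omega$
put $\rho=\sum\xi_iP_i$. Differentiating
$\rho-P_l=\sum\xi_i(P_i-P_l)$ gives $|\rho-d|\leq C_n\eta d$,
$|\nabla\rho-\nu_l|\leq C_n\eta$, and the stated bounds for $D^j\rho$.

The rest is the argument of \cite[Chapter I]{FI}. Extend $\rho$ from a
neighborhood of $\partial\Omega$ to a positive smooth function in $\Omega$.
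After a small compactly supported perturbation it is a Morse function, with
finitely many critical points. Since $\Omega$ is connected, a
diffeomorphism of $\Omega$ that is the identity outside a compact set moves
these points into $\omega_0$. Compose with its inverse, and take $d_0$
small.
\end{proof}

Let $p=2m/(m+1)$, so that $1\leq p\leq4/3$. In case (b) we have $p>1$, and
we fix $\delta(n,m)$ so small that the lemma applies and
$32C_n\delta\leq p-1$. In both cases we can then fix $a\geq1$ so large that
\begin{equation}\label{eq:convex}
|D^2\rho|\leq\frac14\Big(\frac{p-1}\rho+a\Big)|\nabla\rho|^2
\quad\text{in }\Omega\setminus\omega_0.
\end{equation}
Indeed, in case (b) the first term suffices in $\{d<d_0\}$, and in all
remaining situations $D^2\rho$ is bounded. The weight is
\[
\phi=F(\rho),\qquad F(r)=\int_0^r z^{p-1}e^{az}\,dz.
\]
Note that $F(\rho)\simeq\rho^p$ and $F'(\rho)\simeq\rho^{p-1}$. We use the
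notation
\[
\sigma=\tau\phi,\qquad \ell=\tau^{-1/p},\qquad b=\tau\rho^{p-1}.
\]
Thus $\sigma\simeq b\rho\simeq(\rho/\ell)^p$, and $\ell(t)$ is the width of
the layer $\{\sigma\leq1\}$. Since $|\theta'|\leq\theta^2/s$ and
$|\theta''|\leq2\theta^3/s^2$, we have
\begin{equation}\label{eq:tau}
4s\leq\theta\leq\tau,\qquad \ell^{-2}=\tau\theta,\qquad
|\tau'|\leq\frac Cs\,\tau\theta,\qquad
|\tau''|\leq\frac C{s^2}\,\tau\theta^2.
\end{equation}

Write $\Phi=\Psi(\rho,t)$, and denote derivatives of $\Psi$ in its first
variable by primes. Then $\Psi'=\frac\sigma{1+\sigma}\tau F'$ and
$\Psi''=k\Psi'$, where
\begin{equation}\label{eq:k}
k=\frac{F'(\rho)}{(1+\sigma)F(\rho)}+\frac{p-1}\rho+a.
\end{equation}
Finally, put $\mu=\Psi''|\nabla\rho|^2$.

\begin{lemma}[Bounds for the weight]\label{lem:bounds}
In $\{\sigma\geq1\}$ we have $\Psi'\simeq b$, $k\leq C/\rho$, and
\begin{gather}
b\geq c\ell^{-1},\qquad kb\geq c\rho^{-2},\qquad kb\geq c\tau,\qquad
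kb^3\geq c\tau^3,\label{eq:lower}\\
|\Delta^2\Phi|+|\Delta\mu|+\mu^2\leq C\sigma^{-1}kb^3,\label{eq:space}\\
\mu|\Phi_t|+|\nabla\Phi||\nabla\Phi_t|+|\Phi_{tt}|\leq Cs^{-1}kb^3.
\label{eq:time}
\end{gather}
\end{lemma}

\begin{proof}
The first two claims follow from the formulas for $\Psi'$ and $k$. From
$\sigma\geq1$ we get $\rho\geq c\ell$, hence
$b\geq c\tau\ell^{p-1}=c\ell^{-1}$. The first term in \eqref{eq:k} gives
$kb\geq c\rho^{-2}$. The last two bounds in \eqref{eq:lower} follow from
$k\geq1$ if $p=1$. If $p>1$ they follow from $k\geq c/\rho$ and $p\leq4/3$.

Next, for $j=2,3,4$,
\[
|D^j\rho|\leq Ck\rho^{2-j},\qquad|\Psi^{(j)}|\leq Ckb\rho^{2-j}.
\]
The first inequality comes from Lemma~\ref{lem:rho}. For the second, write
$\Psi=\tau F-\log(1+\tau F)-\Lambda\tau$. We have
$\tau|F^{(j)}|\leq Cb\,((p-1)\rho^{1-j}+1)$, and the $j$-th derivative of
the logarithm is at most $C\rho^{-j}\leq Ckb\rho^{2-j}$. The chain rule and
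$k\rho\leq C$ now give
$|\Delta^2\Phi|+|\Delta\mu|\leq Ckb\rho^{-2}\leq C\sigma^{-2}kb^3$. Also
$\mu^2\leq Ck^2b^2\leq C\sigma^{-1}kb^3$. This proves \eqref{eq:space}.

The functions $G'(r)$, $rG''(r)$ and $r^2G''(r)$ are bounded. By
\eqref{eq:tau} and $\tau\theta=\ell^{-2}\leq Cb^2$, it follows that
\[
|\Phi_t|\leq Cs^{-1}b^2,\qquad|\nabla\Phi_t|\leq Cs^{-1}\theta b,\qquad
|\Phi_{tt}|\leq Cs^{-2}\theta b^2.
\]
Since $|\nabla\Phi|\leq Cb$, $\mu\leq Ckb$ and $\theta\leq\tau\leq Ckb$, we
obtain \eqref{eq:time}.
\end{proof}

\section{Interior and boundary layer estimates}
\label{sec:two}

\subsection{The interior estimate}

\begin{lemma}[Interior estimate]\label{lem:interior}
There are $L_0\geq2$ and $s_1\geq1$, depending only on $\Omega,\omega,m$,
such that the following holds for $s\geq s_1$. If
$v\in L^2(0,T;H^1(\Omega))$ vanishes in $\{\sigma<L_0\}$ and
$e^\Phi\H v\in L^2(Q)$, then
\[
\int_Qk\big(b|\nabla v|^2+b^3v^2\big)e^{2\Phi}
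\leq C\int_Q|\H v|^2e^{2\Phi}+C\int_{Q_\omega}\tau^3v^2e^{2\Phi}.
\]
\end{lemma}

\begin{proof}
We may treat each component of $v$ separately. Since $e^\Phi$ decays faster
than any power of $t(T-t)$, we may cut off in time and mollify. So assume
that $v$ is smooth and compactly supported in $Q\cap\{\sigma>L_0/2\}$.

Let $z=e^\Phi v$. Then $e^\Phi\H v=Sz+Az$, where
\[
Sz=-\Delta z-(|\nabla\Phi|^2+\Phi_t)z,\qquad
Az=z_t+2\nabla\Phi\cdot\nabla z+(\Delta\Phi)z.
\]
Integration by parts gives
\begin{align*}
2\int_Q Sz\,Az&=\int_Q4D^2\Phi(\nabla z,\nabla z)\\
&\quad+\int_Q\big(4D^2\Phi(\nabla\Phi,\nabla\Phi)
+4\nabla\Phi\cdot\nabla\Phi_t+\Phi_{tt}-\Delta^2\Phi\big)z^2,\\
2\int_Q\mu z\,Sz&=\int_Q2\mu|\nabla z|^2
-\int_Q\big(2\mu|\nabla\Phi|^2+2\mu\Phi_t+\Delta\mu\big)z^2.
\end{align*}
Since $(Sz+Az)^2\geq2Sz\,Az+2\mu z\,Sz-\mu^2z^2$, we obtain
\begin{equation}\label{eq:comm}
\begin{aligned}
\int_Q|\H v|^2e^{2\Phi}&\geq
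\int_Q\big(4D^2\Phi(\nabla z,\nabla z)+2\mu|\nabla z|^2\big)\\
&\quad+\int_Q\big(4D^2\Phi(\nabla\Phi,\nabla\Phi)-2\mu|\nabla\Phi|^2+R\big)z^2,
\end{aligned}
\end{equation}
where $|R|\leq C(L_0^{-1}+s^{-1})kb^3$ on the support of $z$, by
\eqref{eq:space} and \eqref{eq:time}.

Now $D^2\Phi=\Psi''\nabla\rho\otimes\nabla\rho+\Psi'D^2\rho$. Outside
$\omega_0$, \eqref{eq:convex} and \eqref{eq:k} give
$|\Psi'D^2\rho|\leq\mu/4$. As $\nabla\Phi$ is parallel to $\nabla\rho$, we
have there
\[
4D^2\Phi(\nabla z,\nabla z)\geq-\mu|\nabla z|^2,\qquad
4D^2\Phi(\nabla\Phi,\nabla\Phi)\geq3\mu|\nabla\Phi|^2,
\]
and also $\mu\simeq kb$ and $|\nabla\Phi|\simeq b$. Hence, for large $L_0$
and $s_1$, the total integrand on the right of \eqref{eq:comm} is at least
$ck(b|\nabla z|^2+b^3z^2)$ outside $\omega_0$. In $\omega_0$ we have
$k\simeq1$ and $b\simeq\tau$, and the integrand is at least
$-C(\tau|\nabla z|^2+\tau^3z^2)$. Since
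$|\nabla z-e^\Phi\nabla v|\leq Cb|z|$, this proves the lemma with the extra
term $C\int_{\omega_0\times(0,T)}\tau|\nabla v|^2e^{2\Phi}$ on the right.

To remove it, take $\xi\in C_c^\infty(\omega)$ with $\xi=1$ on $\omega_0$,
multiply $\H v$ by $\xi^2\tau e^{2\Phi}v$, and integrate by parts. In
$Q_\omega$ we have $|\nabla\Phi|\leq C\tau$ and
$|\Phi_t|+|\tau'|\leq C\tau^2$. Young's inequality then gives
\[
\int_Q\xi^2\tau|\nabla v|^2e^{2\Phi}
\leq C\int_{Q_\omega}\big(|\H v|^2+\tau^3v^2\big)e^{2\Phi}.\qedhere
\]
\end{proof}

\subsection{The boundary layer estimate}

Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=1$ on $(-\infty,1]$ and
$\zeta=0$ on $[2,\infty)$. For $L\geq1$ let $\zeta_L=\zeta(\sigma/L)$. We
have $|\nabla\sigma|\leq C\sigma/\rho$, $|D^2\sigma|\leq C\sigma/\rho^2$
and $|\sigma_t|\leq C\sigma\theta$. Therefore
\begin{equation}\label{eq:cutoff}
|\nabla\zeta_L|^2+|\Delta\zeta_L|+|\partial_t\zeta_L|
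\leq C\ell^{-2}\chi_{\{L\leq\sigma\leq2L\}},
\end{equation}
with $C$ independent of $L$. The next lemma is the only step in the proof
of Theorem~\ref{thm:carleman} that uses \eqref{eq:diss}.

\begin{lemma}[Boundary layer estimate]\label{lem:layer}
For $L\geq1$ and $M\geq0$ there is $s_2=s_2(\Omega,\omega,m,L,M)$ such that,
for $s\geq s_2$ and $w\in\S(M)$,
\begin{multline*}
\int_{\{\sigma\leq L\}}\big(\ell^{-2}|\nabla w|^2+\ell^{-4}w^2\big)
e^{-2\Lambda\tau}\\
\leq CL^4e^{-2G(L)}\int_{\{\sigma\geq L\}}kb^3w^2e^{2\Phi}
+CL^4\int_Q|\H w|^2e^{2\Phi}.
\end{multline*}
The constant $C$ does not depend on $L$ or $M$.
\end{lemma}

\begin{proof}
Let $y=\zeta_Lw$, and let $\gamma\in C_c^\infty(0,T)$ be nonnegative. The
function $\Theta=\gamma(1-\zeta_L^2)$ belongs to $C_c^\infty(Q)$, and so
\[
-\frac12\int_Q\Theta_tw^2+\int_Q\nabla w\cdot\nabla(\Theta w)
=\int_Q\Theta w\,\H w.
\]
Test \eqref{eq:diss} with $\gamma$ and subtract this identity. Since
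$\nabla w\cdot\nabla(\zeta_L^2w)=|\nabla y|^2-|\nabla\zeta_L|^2w^2$, the
bound \eqref{eq:cutoff} yields
\begin{equation}\label{eq:energy}
\begin{aligned}
\int_Q\gamma|\nabla y|^2
&\leq\frac12\int_Q|\gamma'|y^2+M\int_\Sigma\gamma y^2
+\int_Q\gamma|y||\H w|\\
&\quad+C\int_{\{L\leq\sigma\leq2L\}}\gamma\ell^{-2}w^2.
\end{aligned}
\end{equation}
By approximation we may take $\gamma=\ell^{-2}e^{-2\Lambda\tau}$, which
vanishes to infinite order at $0$ and $T$. By \eqref{eq:tau},
$|\gamma'|\leq Cs^{-1}\ell^{-2}\gamma$.

The function $y(\cdot,t)$ vanishes where $d>CL\ell$, and $L\ell$ is small
when $s$ is large. Integrating along vertical segments in the boundary
charts gives
\begin{equation}\label{eq:poincare}
\int_\Omega y^2\leq CL^2\ell^2\int_\Omega|\nabla y|^2,\qquad
\int_{\partial\Omega}y^2\leq CL\ell\int_\Omega|\nabla y|^2.
\end{equation}
Hence the first three terms on the right of \eqref{eq:energy} add up to at
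most
\[
\Big(\frac{CL^2}s+CML\sup_t\ell+\frac14\Big)\int_Q\gamma|\nabla y|^2
+CL^2\int_Q\gamma\ell^2|\H w|^2.
\]
As $\ell\leq s^{-3/4}$, the factor in parentheses is at most $1/2$ for
$s\geq s_2$. We absorb this term and use \eqref{eq:poincare} once more:
\[
\int_Q\gamma\big(|\nabla y|^2+\ell^{-2}y^2\big)
\leq CL^2\int_{\{L\leq\sigma\leq2L\}}\ell^{-4}w^2e^{-2\Lambda\tau}
+CL^4\int_Q|\H w|^2e^{-2\Lambda\tau}.
\]
In $\{L\leq\sigma\leq2L\}$ we have $\rho\leq CL\ell$, so \eqref{eq:lower}
gives $kb^3\geq c\sigma^2\rho^{-4}\geq cL^{-2}\ell^{-4}$. In the same set
$e^{-2\Lambda\tau}\leq e^{-2G(L)}e^{2\Phi}$. Finally,
$e^{-2\Lambda\tau}\leq e^{2\Phi}$ everywhere and $y=w$ in
$\{\sigma\leq L\}$. The lemma follows.
\end{proof}

\section{Unique continuation: proofs}
\label{sec:uc-proofs}

\begin{proof}[Proof of Theorem~\ref{thm:carleman}]
Let $Z$ be the sum of the two integrals on the right of
\eqref{eq:carleman}, and set
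\begin{align*}
X&=\int_{\{\sigma\geq2L_0\}}k\big(b|\nabla w|^2+b^3w^2\big)e^{2\Phi},\\
Y&=\int_{\{\sigma\leq2L_0\}}\big(\ell^{-2}|\nabla w|^2+\ell^{-4}w^2\big)
e^{-2\Lambda\tau}.
\end{align*}
Both are finite, because the weights are bounded by powers of $\tau$ times
$Ce^{-\Lambda\tau}$. In $\{\sigma\leq2L_0\}$ we have
$e^{2\Phi}\leq Ce^{-2\Lambda\tau}$. Apply Lemma~\ref{lem:interior} to
$v=(1-\zeta_{L_0})w$. By \eqref{eq:cutoff},
\[
|\H v|\leq|\H w|
+C\big(\ell^{-1}|\nabla w|+\ell^{-2}|w|\big)\chi_{\{\sigma\leq2L_0\}},
\]
and therefore $X\leq C(Y+Z)$. On the other hand, for $L\geq2L_0$ and
$s\geq s_2$, Lemma~\ref{lem:layer} gives
\[
Y\leq CL^4e^{-2G(L)}X+CL^4Z.
\]
Since $L^4e^{-2G(L)}=L^4(1+L)^2e^{-2L}$ tends to $0$, we can fix
$L=L(\Omega,\omega,m)$ so that the two inequalities imply $X+Y\leq CZ$.
We then take $s_0=\max\{s_1,s_2\}$. By \eqref{eq:lower}, and because
$\ell^{-2}\geq\tau$ and $\ell^{-4}\geq\tau^3$, the left side of
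\eqref{eq:carleman} is at most $C(X+Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
Here constants may depend on $M$. Since $\tau\geq s$, we can fix $s\geq s_0$
so large that the contribution of $M(|w|+|\nabla w|)$ to the right side of
\eqref{eq:carleman} is absorbed by the left side. We have
$\tau^3e^{2\Phi}\leq C$ in $Q$, and $e^{2\Phi}\geq e^{-C/T^m}$ for
$T/4<t<3T/4$. Hence
\[
\int_{T/4}^{3T/4}\|w(t)\|_{L^2(\Omega)}^2\,dt
\leq e^{C/T^m}\big(\|w\|_{L^2(Q_\omega)}^2+\|f\|_{L^2(Q)}^2\big).
\]
Next, \eqref{eq:diss}, the trace inequality
\begin{equation}\label{eq:trace}
\|v\|_{L^2(\partial\Omega)}^2\leq C\|v\|_{L^2(\Omega)}\|v\|_{H^1(\Omega)},
\end{equation}
and Gronwall's lemma give
$\|w(T)\|_{L^2(\Omega)}^2\leq C\|w(t)\|_{L^2(\Omega)}^2+C\|f\|_{L^2(Q)}^2$
for $0<t<T$. It remains to average over $t\in(T/4,3T/4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
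The function $w=e^{-\lambda t}u$ belongs to $\S(M)$, and
$|\H w|\leq|\Delta u+\lambda u|$. Theorem~\ref{thm:obs} gives the estimate
with the factor $\exp(\lambda T+C/T^m)$. Choose $T=\lambda^{-1/(m+1)}$.
\end{proof}

\part{Monotone Boundary Laws}
\label{part:two}

\section{Normalization}
\label{sec:norm2}

In this part all functions are real valued, and $\|\cdot\|$ and
$(\cdot,\cdot)$ refer to $L^2(\Omega)$.

\begin{definition}
A \emph{boundary law} is a Borel function
$j:\partial\Omega\times\R\to[0,\infty]$, convex and lower semicontinuous in
its second variable, such that
\[
E(v)=\frac12\int_\Omega|\nabla v|^2+\int_{\partial\Omega}j(x,v)
\]
is finite for some $v\in H^1(\Omega)$. We set $E=\infty$ on
$L^2(\Omega)\setminus H^1(\Omega)$.
\end{definition}

The graph $\beta(x,\cdot)$ of the Introduction is the subdifferential of
$j(x,\cdot)$. For the Signorini condition, $j(x,r)=0$ if $r\geq\psi(x)$ and
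$j(x,r)=\infty$ otherwise. The obstacle $\psi$ may be any Borel function
lying below the trace of an $H^1$ function. For the radiation law,
$j=|r|^5/5$. For the mixed problem with a Borel Dirichlet set $D$,
$j(x,r)=\infty$ if $x\in D$ and $r\neq0$, and $j(x,r)=0$ otherwise.

\begin{definition}
A \emph{solution} with law $j$ and source $f\in L^2(Q)$ is a function
$u\in C([0,T];L^2(\Omega))$ with $u_t\in L^2_\loc((0,T];L^2(\Omega))$ such
that, for a.e.\ $t$,
\begin{equation}\label{eq:vi}
(u_t-f,v-u)+E(v)\geq E(u)\quad\text{for all }v\in L^2(\Omega).
\end{equation}
\end{definition}

\section{Known results}
\label{sec:known}

The functional $E$ is convex and lower semicontinuous on $L^2(\Omega)$. Its
domain is dense, being invariant under addition of $C_c^\infty(\Omega)$.
The following is therefore a case of \cite[Th\'eor\`emes 3.4 and 3.6]{Br}.

\begin{theorem}[Existence and uniqueness]\label{thm:brezis}
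For $u_0\in L^2(\Omega)$ and $f\in L^2(Q)$ there is a unique solution with
$u(0)=u_0$. The function $E(u(t))$ is integrable on $(0,T)$ and locally
absolutely continuous on $(0,T]$, and
$\|u_t\|^2+\frac d{dt}E(u)=(f,u_t)$ a.e.\qed
\end{theorem}

For $q\in L^\infty(\Sigma)$, $h\in L^2(Q_\omega)$ and $w_0\in L^2(\Omega)$,
the Robin problem
\begin{equation}\label{eq:robin}
\H w=\chi_\omega h\ \text{ in }Q,\qquad
\partial_\nu w+qw=0\ \text{ on }\Sigma,\qquad w(0)=w_0
\end{equation}
has a unique weak solution in
$W=L^2(0,T;H^1(\Omega))\cap H^1(0,T;H^1(\Omega)^*)$, and this solution
satisfies the energy identity; see \cite[Chapter 3]{LM}. We also need the
Kakutani--Fan--Glicksberg theorem \cite{Gl}.

\begin{theorem}[Fixed points]\label{thm:fixed}
Let $\K$ be a nonempty compact convex subset of a Hausdorff locally convex
space. If a set-valued map $\mathcal F$ from $\K$ to $\K$ has closed graph
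and nonempty convex values, then $z\in\mathcal F(z)$ for some $z\in\K$.\qed
\end{theorem}

\section{Controllability: statement of main results}
\label{sec:control}

Recall that $m$ is admissible for $\Omega$ and that $0<T\leq1$.

\begin{theorem}[Uniform cost for Robin conditions]\label{thm:robin}
Let $q\in L^\infty(\Sigma)$ with $q\geq-M$, and let $w_0\in L^2(\Omega)$.
There is a control $h$ such that the solution of \eqref{eq:robin} satisfies
$w(T)=0$, and $\|h\|_{L^2(Q_\omega)}\leq e^{C/T^m}\|w_0\|$ with
$C=C(\Omega,\omega,m,M)$.
\end{theorem}

\begin{theorem}[Observability of differences]\label{thm:diff}
If $u$ and $\bar u$ are solutions with the same law and the same source,
then, with $C=C(\Omega,\omega,m)$,
\[
\|u(T)-\bar u(T)\|\leq e^{C/T^m}\|u-\bar u\|_{L^2(Q_\omega)}.
\]
\end{theorem}

\begin{theorem}[Exact controllability to trajectories]\label{thm:control}
Let $\bar u$ be a solution with any law $j$ and any source $f\in L^2(Q)$,
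and let $u_0\in L^2(\Omega)$. There is $h\in L^2(Q_\omega)$ such that the
solution $u$ with law $j$, source $f+\chi_\omega h$ and $u(0)=u_0$
satisfies $u(T)=\bar u(T)$. Moreover,
\[
\|h\|_{L^2(Q_\omega)}\leq e^{C/T^m}\|u_0-\bar u(0)\|,\qquad
C=C(\Omega,\omega,m).
\]
\end{theorem}

For $T>1$ one applies the theorem on $(0,1)$ and sets $h=0$ afterwards.

\section{Controllability: proofs}
\label{sec:control-proofs}

\begin{proof}[Proof of Theorem~\ref{thm:robin}]
Let $z\in W$ be any solution of $z_t+\Delta z=0$ with
$\partial_\nu z+qz=0$. By the energy identity, $z(\cdot,T-t)$ belongs to
$\S(M)$. Theorem~\ref{thm:obs} gives
$\|z(0)\|\leq e^{C/T^m}\|z\|_{L^2(Q_\omega)}$. Thus
$z|_{Q_\omega}\mapsto-(w_0,z(0))$ is a well defined linear functional on a
subspace of $L^2(Q_\omega)$, of norm at most $e^{C/T^m}\|w_0\|$. Let
$h\in L^2(Q_\omega)$ represent it, with the same norm. Then
\[
(w(T),z(T))=(w_0,z(0))+\int_{Q_\omega}hz=0.
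\]
Since $z(T)\in L^2(\Omega)$ is arbitrary, $w(T)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Replace $v$ by $u+r(v-u)$ in \eqref{eq:vi} and let $r\to0+$. By convexity
of $j$,
\[
(u_t-f,v-u)+\int_\Omega\nabla u\cdot\nabla(v-u)
+\int_{\partial\Omega}\big(j(x,v)-j(x,u)\big)\geq0
\]
for $v\in H^1(\Omega)$. Taking $v-u\in C_c^\infty(\Omega)$ shows that
$\H u=f$. Now take $v=\bar u$, and add the inequality obtained by
exchanging $u$ and $\bar u$. The boundary integrals cancel. Hence
$w=u-\bar u$ belongs to $\S(0)$ and $\H w=0$, so Theorem~\ref{thm:obs}
applies.
\end{proof}

For the last theorem we use the Moreau--Yosida approximations
\[
j_\epsilon(x,r)=\inf_{z\in\R}\Big(j(x,z)+\frac{|r-z|^2}{2\epsilon}\Big),
\qquad\beta_\epsilon=\partial_rj_\epsilon,
\]
and the corresponding energies $E_\epsilon\leq E$. For a.e.\ $x$, the
function $j_\epsilon$ increases to $j$ as $\epsilon\downarrow0$, and
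$\beta_\epsilon(x,\cdot)$ is nondecreasing and $1/\epsilon$-Lipschitz; see
\cite[Chapter II]{Br}. Also $\beta_\epsilon^2\leq2j_\epsilon/\epsilon$, so
$\beta_\epsilon(\cdot,v)\in L^2(\partial\Omega)$ for all
$v\in L^2(\partial\Omega)$. The solution with law $j_\epsilon$ is the
unique weak solution in $W$ with boundary condition
$\partial_\nu u+\beta_\epsilon(x,u)=0$.

\begin{lemma}[Convergence of approximations]\label{lem:limit}
Let $y_\epsilon$ be the solution with law $j_\epsilon$, source $f_\epsilon$
and initial state $y_0$. Suppose that $f_\epsilon\to f$ weakly in $L^2(Q)$
along a sequence $\epsilon\to0$. Then $y_\epsilon$ converges in
$C([0,T];L^2(\Omega))$ to the solution with law $j$, source $f$ and initial
state $y_0$.
\end{lemma}

\begin{proof}
For $v$ with $E(v)<\infty$, \eqref{eq:vi} gives
\begin{equation}\label{eq:evi}
\frac12\frac d{dt}\|y_\epsilon-v\|^2+E_\epsilon(y_\epsilon)
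\leq E(v)+(f_\epsilon,y_\epsilon-v).
\end{equation}
Thus $\sup_t\|y_\epsilon\|$ and $\int_0^TE_\epsilon(y_\epsilon)$ are
bounded uniformly in $\epsilon$, and
$\|y_\epsilon(t)-v\|^2\leq\|y_0-v\|^2+C_v\sqrt t$ with $C_v$ independent of
$\epsilon$. Since such $v$ are dense, the $y_\epsilon$ are equicontinuous
at $t=0$. Multiplying the identity in Theorem~\ref{thm:brezis} by $t$, we
also bound $\int_0^Tt\|\partial_ty_\epsilon\|^2$ and
$\sup_t tE_\epsilon(y_\epsilon)$. By the theorems of Rellich and
Arzel\`a--Ascoli, a subsequence converges in $C([0,T];L^2(\Omega))$ to some
$y$ with $y(0)=y_0$ and $\sqrt t\,y_t\in L^2(Q)$. The convergence is weak in
$L^2(0,T;H^1(\Omega))$ and, by \eqref{eq:trace}, strong in $L^2(\Sigma)$.

For fixed $\epsilon'$ we have $E_\epsilon\geq E_{\epsilon'}$ when
$\epsilon<\epsilon'$. Lower semicontinuity, followed by monotone
convergence as $\epsilon'\to0$, gives
$\liminf\int_{t_1}^{t_2}E_\epsilon(y_\epsilon)\geq\int_{t_1}^{t_2}E(y)$ for
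all $t_1<t_2$. We may therefore integrate \eqref{eq:evi} over $(t_1,t_2)$
and pass to the limit. Differentiating at the common Lebesgue points of
$y_t$, $f$ and $E(y)$, we obtain \eqref{eq:vi} for $y$. By uniqueness, the
whole sequence converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:control}]
Let $w_0=u_0-\bar u(0)$ and $K=e^{C/T^m}\|w_0\|$, where $C$ is the constant
of Theorem~\ref{thm:robin} for $M=0$.

\medskip\emph{Step 1: The law $j_\epsilon$.}
Let $\bar u_\epsilon$ be the solution with law $j_\epsilon$, source $f$ and
initial state $\bar u(0)$. The set
\[
\K=\big\{(q,h)\in L^2(\Sigma)\times L^2(Q_\omega)\mid
0\leq q\leq1/\epsilon,\ \|h\|_{L^2(Q_\omega)}\leq K\big\}
\]
is convex, and it is compact and metrizable in the weak topology. Denote
the solution of \eqref{eq:robin} by $w[q,h]$.

Suppose that $(q_i,h_i)\to(q,h)$ weakly in $\K$. The functions $w[q_i,h_i]$
are bounded in $W$. By the Aubin--Lions lemma and \eqref{eq:trace}, their
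traces are precompact in $L^2(\Sigma)$. So we can pass to the limit in
\eqref{eq:robin}, and uniqueness gives
\begin{equation}\label{eq:cont}
w[q_i,h_i]\to w[q,h]\quad\text{weakly in $W$ and strongly in $L^2(\Sigma)$}.
\end{equation}
In particular, the values at time $T$ converge weakly in $L^2(\Omega)$.

Let $\mathcal F(q,h)$ be the set of $(q',h')\in\K$ such that
$w[q,h'](T)=0$ and
\[
q'\,w[q,h]=\beta_\epsilon\big(x,\bar u_\epsilon+w[q,h]\big)
-\beta_\epsilon(x,\bar u_\epsilon)\quad\text{a.e.\ on }\Sigma.
\]
Both conditions are affine in $(q',h')$, so this set is convex. It is also
nonempty. Indeed, Theorem~\ref{thm:robin} provides $h'$, and for $q'$ we
take the difference quotient of $\beta_\epsilon$ where $w[q,h]\neq0$, and
$0$ elsewhere. The graph of $\mathcal F$ is closed, by \eqref{eq:cont} and
the Lipschitz continuity of $\beta_\epsilon$.

Let $(q_\epsilon,h_\epsilon)$ be a fixed point given by
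Theorem~\ref{thm:fixed}. Then
$u_\epsilon=\bar u_\epsilon+w[q_\epsilon,h_\epsilon]$ is the solution with
law $j_\epsilon$, source $f+\chi_\omega h_\epsilon$ and initial state
$u_0$. It satisfies $u_\epsilon(T)=\bar u_\epsilon(T)$.

\medskip\emph{Step 2: Passage to the limit.}
The bound $K$ does not depend on $\epsilon$. Along a sequence
$\epsilon\to0$, the controls $h_\epsilon$ therefore converge weakly to some
$h$ with $\|h\|_{L^2(Q_\omega)}\leq K$. Let $u$ be the solution with law
$j$, source $f+\chi_\omega h$ and initial state $u_0$. By
Lemma~\ref{lem:limit}, $u_\epsilon(T)\to u(T)$ and
$\bar u_\epsilon(T)\to\bar u(T)$. Hence $u(T)=\bar u(T)$.
\end{proof}

\section*{Concluding remarks and open problems}

The proofs use no regularity of the solutions up to the boundary beyond the
energy class, and no information on the free boundary. We mention two
questions that they do not answer.

\subsection*{General Lipschitz domains}
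Flatness was used to construct $\rho$ and to obtain \eqref{eq:convex} with
$p\leq4/3$. Sharp corners force larger exponents $p$. Lemma~\ref{lem:layer},
however, needs $|\tau'|\leq c\,\tau^{2/p}$, and for $p\geq2$ this is
incompatible with $\tau$ becoming infinite in finite time. We do not know
whether Theorem~\ref{thm:control} holds, for instance, in all convex
domains.

\subsection*{Backward uniqueness}
Theorem~\ref{thm:diff} shows that two solutions which agree in $Q_\omega$
agree at time $T$. It does not decide whether two different solutions of
the Signorini problem in a bounded domain, with the same source, can
coincide at time $T$.

\end{document}
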